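\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theoint}{Theorem}
\renewcommand{\thetheoint}{\Alph{theoint}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remint}{Remark}
\numberwithin{equation}{section}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\E}{\mathbb E}
\newcommand{\Sch}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cHom}{\mathcal Hom}
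\newcommand{\pH}{{}^{p}\!H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\title[Low-lying zeros of symmetric powers with large support]{Low-lying zeros of symmetric power $L$-functions of elliptic curves over $\Fq(t)$:\\ the density conjecture with large support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and statement of the results}

\subsection{The families of $L$-functions considered}

Ricotta \& Royer \cite{RiRo} studied the low-lying zeros of the $r$-th symmetric power $L$-functions of primitive forms of large prime level. They confirmed the predictions of Katz \& Sarnak for test functions whose Fourier transform is supported in an interval of length about $1/r^2$, and they pointed to the support $[-1,1]$ as the barrier to be passed. In this paper we go arbitrarily far beyond this barrier, for every $r$, for elliptic curves over a rational function field whose field of constants is large but \emph{fixed}.

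Let $q$ be a power of a prime $p\geq5$. Let $\cE_n$ be the set of pairs $y=(A,B)$ of binary forms over $\Fq$, of degrees $4n$ and $6n$, such that
\[
\Delta=4A^3+27B^2
\]
is squarefree. The elliptic curve $E_y\colon x_2^2=x_1^3+Ax_1+B$ over $\Fq(t)$ corresponds to a primitive form of squarefree level $\Delta$. At a place $\fp\nmid\Delta$, let $g_\fp$ be the $r$-th symmetric power of the Frobenius class of $E_y$ in $SU(2)$. If $\fp\mid\Delta$, let $g_\fp$ be the scalar $(a_\fp|\fp|^{-1/2})^r$, where $a_\fp=1$ for split and $a_\fp=-1$ for non-split reduction. With $u=q^{1/2-s}$, the symmetric power $L$-function is
\[
L(\Sym^rE_y,s)=\Lambda_y(u)=\prod_\fp\det\left(1-|\fp|^{-1/2}u^{\deg\fp}g_\fp\right)^{-1}.
\]
By the work of Grothendieck and Deligne (see \S\ref{sec_geo}),
\begin{equation}\label{eq_fact}
\Lambda_y(u)=\Lambda_0(u)\det(1-u\Theta_y).
\end{equation}
The factor $\Lambda_0(u)=\det(1-u\Theta_0)$ depends on neither $n$ nor $y$. Its degree is $2\sigma_r$, where $\sigma_r$ is the dimension of the space of cusp forms of level $1$ and weight $r+2$. Thus $\Lambda_0=1$ if $r$ is odd or $r\leq 8$. The matrix $\Theta_y$ is a conjugacy class of the compact group
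\[
G=\begin{cases}USp(N)&\text{if $r$ is even,}\\ O(N)&\text{if $r$ is odd,}\end{cases}
\qquad N=12rn-2(r+1)-2\sigma_r.
\]
The sign of the functional equation is $\epsilon_y=\det\Theta_y$. We write $\E_n$ for the mean over $\cE_n$ and, if $r$ is odd, $\E_n^\epsilon$ for the mean over the $y$ with $\epsilon_y=\epsilon$. All limits are taken as $n\to\infty$ with $q$ fixed.

\subsection{Symmetry type and central vanishing}

Throughout, $\Phi,\Phi_1,\Phi_2,\dotsc$ are even Schwartz functions with Fourier transform supported in $[-\nu,\nu]$. If $U\in G$ has eigenvalues $e^{i\theta_j}$, its \emph{one-level density} is
\begin{equation}\label{eq_D}
D[\Phi](U)=\sum_{j=1}^N\sum_{l\in\mathbb Z}\Phi\left(\frac N{2\pi}(\theta_j+2\pi l)\right)
=\widehat\Phi(0)+\frac2N\sum_{k\geq1}\widehat\Phi\left(\frac kN\right)\tr U^k.
\end{equation}
For $U=\Theta_y$, this is the usual sum over the normalised zeros of $\Lambda_y/\Lambda_0$.

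\begin{theoint}\label{thm_A}
For every $r\geq1$ there are constants $q_0(r)$ and $c(r)>0$ such that the following holds when $q\geq q_0(r)$ and $\nu\leq c(r)\log q$. If $r$ is even, then
\[
\lim\E_nD[\Phi](\Theta_y)=\int_{\mathbb R}\Phi(x)\left(1-\frac{\sin2\pi x}{2\pi x}\right)dx.
\]
If $r$ is odd, each sign $\epsilon=\pm1$ occurs with limiting frequency $1/2$ and
\[
\lim\E^\epsilon_nD[\Phi](\Theta_y)=\int_{\mathbb R}\Phi(x)\left(1+\epsilon\frac{\sin2\pi x}{2\pi x}\right)dx+\frac{1-\epsilon}2\Phi(0).
\]
\end{theoint}

These are the densities of $Sp$, $SO(\mathrm{even})$ and $SO(\mathrm{odd})$. Hence, given any $r$ and any compact support, the density conjecture holds over every large enough $\Fq$ of characteristic at least $5$.

\begin{theoint}\label{thm_B}
Let $q\geq q_0(r)$, and let $\rho_y$ be the order of vanishing of $\Lambda_y/\Lambda_0$ at the central point. Then
\[
\limsup\E_n\left(\rho_y-\frac{1-\epsilon_y}2\right)\ll_r
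\begin{cases}(\log q)^{-3}&\text{if $r$ is even,}\\(\log q)^{-1}&\text{if $r$ is odd.}\end{cases}
\]
In particular, the same bound holds for the upper density of the curves for which $\rho_y$ is larger than the sign of the functional equation requires.
\end{theoint}

\begin{remint}
Over $\mathbb Q$, the supports obtained in \cite{Gu,RiRo} decay like $1/r^2$; see \cite{ILS} for $r=1,2$. In our family, the independence of the local factors gives $\nu$ of order $1/r$. For large $r$, neither range gives any non-vanishing. For $r=1$ and all curves over $\Fq(t)$, Bal\c{c}\i k \cite{Ba} reaches the support $7/9$ that Young \cite{Yo} obtained over $\mathbb Q$. Katz \cite{Ka} computed the monodromy of Weierstrass families, which governs the regime where $q\to\infty$ first.
\end{remint}

\begin{remint}
The closest earlier result is due to Wang \cite{Wa}, who obtained arbitrarily large support, for large fixed $q$, for quadratic Dirichlet $L$-functions. It rests on the uniform twisted homological stability of braid groups \cite{BDPW,MPPRW}. The passage from stability or vanishing of cohomology to statistics at fixed $q$ comes from these papers and from \cite{EVW,Sa}. Our parameter spaces are not configuration spaces, and we prove the required stability theorem directly in characteristic $p$.
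\end{remint}

\begin{remint}
We obtain no improvement of the support over $\mathbb Q$. Over $\Fq(t)$, we treat the forms attached to elliptic curves, and not all primitive forms of a given level.
\end{remint}

\subsection{Higher moments of the one-level density}

Put $\kappa=1$ if $r$ is even and $\kappa=2$ if $r$ is odd.

\begin{theoint}\label{thm_C}
Let $F=D[\Phi_1]\dotsm D[\Phi_m]$. We have
\[
\E_nF(\Theta_y)=\int_GF(U)\,dU+o(1)
\]
in each of the following cases:
\begin{enumerate}
\item $q\geq q_0(r)$, $\nu\leq c(r)\log q$, and either $m=1$, or $r$ is odd and $m\leq3$;
\item $m\nu<\kappa$ and $q\geq q_0(r,m,\nu)$.
\end{enumerate}
If $r$ is odd, the same formula holds for $\E_n^\epsilon$ and the Haar probability measure of the component $\det U=\epsilon$, in case (1), and in case (2) if $m\nu<1$.
\end{theoint}

\begin{remint}
The $m$-level density is a polynomial in $\epsilon_y$ and in one-level densities of products of the test functions. So, for odd $r$, the signed two-level and three-level densities also follow the predictions of Katz \& Sarnak for arbitrarily large support.
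\end{remint}

\begin{theoint}\label{thm_D}
If $m\nu<\kappa$ and $q\geq q_0(r,m,\nu)$, the $m$-th centred moment of $D[\Phi](\Theta_y)$ tends to $0$ for odd $m$ and, for even $m$, to
\[
\frac{m!}{2^{m/2}(m/2)!}\left(2\int_{\mathbb R}|x|\widehat\Phi(x)^2dx\right)^{m/2}.
\]
\end{theoint}

\begin{remint}
The corresponding range in \cite{RiRo} is $m\nu<4/(r(r+2))$. For even $r$, our range is the one in which Hughes \& Rudnick \cite{HuRu} found mock-Gaussian behaviour for the symplectic group itself.
\end{remint}

\subsection{Sketch of the proof}

The mean over $\cE_n$ of a Dirichlet polynomial of length $q^k$ is easy to compute when $n$ is large compared with $k$. We show that this mean hardly changes when $n$ is increased. Allowing $A$ and $B$ to have poles at a point embeds the space of equations of height $n$ in that of height $n+1$. Theorem~\ref{thm_stab} states that this induces an isomorphism on the top $cn$ cohomology groups of the relevant sheaves, with $c$ independent of $k$.

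The proof has three steps. First, a class which obstructs stability survives when we also stabilise at about $n$ other generic points. Second, by a Lefschetz argument, the class is detected on equations which are highly non-minimal at all these points. Third, near such an equation the problem is a product of local problems. At many of the points, classical invariant theory shows that the local problem is stable in degree $0$. In low total degree one such factor is always present, and it kills the class.

\subsection{Organisation of the paper}

Section~\ref{sec_back} gives the background. The local tools are prepared in section~\ref{sec_tech}, and the stability theorem is proved in section~\ref{sec_stab}. Theorems~\ref{thm_A}--\ref{thm_D} are deduced in section~\ref{sec_stat}. Two auxiliary lemmas are proved in appendix~\ref{sec_app}.

\subsection*{Notations}
We fix a prime $\ell\neq p$ and identify $\Ql$ with $\mathbb C$. We put $X=\mathbb P^1$ and $\Bbbk=\overline{\mathbb F}_p$. In sections~\ref{sec_tech} and~\ref{sec_stab} we work over $\Bbbk$ and omit Tate twists. For a partition $\lambda$, we write $\lambda'$ for its conjugate and $\Sch_\lambda$ for the Schur functor, and we put $\tau_K(\lambda)=\sum_{i>K}\lambda_i$. For perverse sheaves we follow \cite{BBD}.

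\section{Geometric and probabilistic background}\label{sec_back}

\subsection{Geometric background}\label{sec_geo}

Let $\mathcal H$ be the sheaf on $\Aff^2$ given by the $H^1$ of the cubics $x_2^2=x_1^3+Ax_1+B$, and let $\cF=\Sym^r\mathcal H$. It is equivariant for the action $\gamma\cdot(A,B)=(\gamma^4A,\gamma^6B)$ of $\Gm$, and it vanishes at the origin. On $\overline{\mathcal M}=[(\Aff^2\setminus0)/\Gm]$, it is the self-dual middle extension of a lisse sheaf of rank $r+1$, with a stalk of dimension one at the cusp. It has cohomology only in degree one there, and
\[
V_0=H^1(\overline{\mathcal M},\cF)=H^1(\Aff^2\setminus0,\cF)
\]
is pure of dimension $2\sigma_r$ \cite{De69,De80}.

For a line bundle $\cL$ of degree $n\geq1$ on $X$, let
\[
\cA(\cL)=H^0(\cL^4)\oplus H^0(\cL^6),
\]
an affine space of dimension $10n+2$. Its restriction map to an effective divisor of degree at most $4n+1$ is surjective; we call this \emph{independence of jets}. A point $y=(A,B)$ defines a sheaf $\cF_y$ on $X$ and a section $W=2A\,dB-3B\,dA$ of $\cL^{10}\otimes\Omega^1_X$. Since $A\,d\Delta-3\Delta\,dA=27BW$, a zero of $\Delta$ is multiple if and only if $W$ vanishes there.

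If $W\neq0$, the $j$-invariant is not constant. Then $\cF_y$ is tame, has no punctual section, and is irreducible on $\{\Delta\neq0\}$, because the monodromy of $E_y$ is Zariski dense in $SL_2$ \cite[3.5.5]{De80}. For a finite set $Z\subset X$, the complex $R\Gamma_c(X\setminus Z,\cF_y)$ therefore lies in degree one. We obtain a constructible sheaf $\cV^Z$ on $\cA(\cL)$ with
\[
\cV^Z_y=H^1_c(X\setminus Z,\cF_y)\ \text{ if }W\neq0,\qquad \cV^Z_y=0\ \text{ if }W=0.
\]
It carries a $(-1)^{r+1}$-symmetric cup product $\langle\,,\rangle$. Over a finite field, we twist it so that its weights are $\leq0$. If $z\in Z$, the sheaf $\cV^Z$ on $\cA(\cL(z))$ restricts to the sheaf $\cV^Z$ on $\cA(\cL)$.

On the locus where $\Delta$ is squarefree, $\cV^\emptyset$ is lisse and pure of rank $12rn-2(r+1)$, and its pairing is perfect. Pull-back by the finite map $X\to\overline{\mathcal M}$ embeds $V_0$ in it as a non-degenerate constant subsheaf. We call the orthogonal complement the \emph{variable part}. The Frobenius classes of the two parts are $\Theta_0$ and $\Theta_y$, whence \eqref{eq_fact}.

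\begin{lemma}\label{lem_W}
In $\cA(\cL)$, the locus $W=0$ has codimension at least $2n$. If $Y_0\subset X$ is finite and $1\leq M\leq2n$, the locus where
\[
\sum_{x\in Y_0\cup\{\Delta=0\}}\ord_xW\geq M
\]
(which contains $W=0$) has codimension at least $M/4$.
\end{lemma}

\begin{proof}
Consider jets modulo $z^{w+1}$. If $\ord A=a\leq w$, the linear map $B\mapsto W$ sends $z^i$ to a series of order exactly $a+i-1$, unless $2i=3a$ in $\Bbbk$. So its rank modulo $z^w$ is at least $(w-a)/2$. The condition $\ord W\geq w$ thus has codimension at least $w/2$. Taking $w=4n$ gives the first claim.

A point of the second locus satisfies $\ord_xW\geq w_x$ for some integers $w_x\geq1$ of sum $M$, at points $x\in Y_0\cup\{\Delta=0\}$. The jets involved are independent. A point of $Y_0$ contributes at least $w_x/2$ to the codimension. Any other point can move, but $\Delta(x)=W(x)=0$ has codimension $2$. It contributes at least $\max(2,w_x/2)-1\geq w_x/4$.
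\end{proof}

\subsection{Probabilistic background}

Let $\E_\fp$ be the mean over all $(A,B)$ modulo $\fp^2$. Here $g_\fp$ is the normalised Frobenius on the stalk of $\cF$, so that $g_\fp=0$ if $A\equiv B\equiv0$ modulo $\fp$. The trace formula on $\overline{\mathcal M}$ gives
\begin{equation}\label{eq_mean}
\E_\fp\tr g_\fp=-|\fp|^{-1/2}(1-|\fp|^{-1})\tr\Theta_0^{\deg\fp}.
\end{equation}
We apply this to the other symmetric powers and use the Clebsch--Gordan rule. This yields
\begin{equation}\label{eq_var}
\left(\E_\fp\tr\Sym^2g_\fp,\ \E_\fp\tr{\wedge^2}g_\fp\right)=O_r(|\fp|^{-1/2})+\begin{cases}(1,0)&\text{if $r$ is even,}\\(0,1)&\text{if $r$ is odd.}\end{cases}
\end{equation}

The irreducible characters $\chi_\lambda$ of $G$ are indexed by the \emph{admissible} partitions: those with $\lambda_1'\leq N/2$ for $USp(N)$, and those with $\lambda_1'+\lambda_2'\leq N$ for $O(N)$. In the second case, multiplication by $\det$ replaces $\lambda_1'$ by $N-\lambda_1'$. The restriction of $\Sch_\mu(\mathbb C^N)$ to $G$ only contains characters $\chi_\lambda$ with $\lambda\subset\mu$ \cite{GoWa}. For admissible $\lambda$, Littlewood's identity \cite{KoTe,SSW} states that $\chi_\lambda(U)$ is the coefficient of the Schur function $s_\lambda(x)$ in
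\begin{equation}\label{eq_little}
\mathsf Z(x)^{-1}\prod_i\det(1-x_iU)^{-1},\qquad \mathsf Z(x)=\prod(1-x_ix_j)^{-1}.
\end{equation}
The last product is over $i<j$ for $USp(N)$ and over $i\leq j$ for $O(N)$.

\begin{lemma}\label{lem_rmt}
Let $F$ be $D[\Phi_1]\dotsm D[\Phi_m]$, possibly multiplied by $\det$. As $N\to\infty$, we have $\int_G|F|^2=O(1)$, and $\int_GF\chi_\lambda\to0$ for each fixed $\lambda\neq\emptyset$.
\end{lemma}

\begin{proof}
On each component of $G$, the free eigenangles $\theta_i$ form a determinantal process with kernel $O(N)$ \cite{KaSa}. So the first sum in \eqref{eq_D} has bounded moments for any rapidly decreasing function in place of $\Phi$. The moments of $\tr U^k$ are also bounded for fixed $k$ \cite{DiEv}, and $\chi_\lambda$ is a fixed polynomial in such traces.

Normalise the bi-invariant metric so that $\nabla f\cdot\nabla f'=\sum_i\partial_{\theta_i}f\,\partial_{\theta_i}f'$ for class functions. Then $\chi_\lambda$ is a Laplace eigenfunction with eigenvalue of size $\gg N$. Hence
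\[
\int_GF\chi_\lambda\ll\frac1N\int_G|\nabla F\cdot\nabla\chi_\lambda|.
\]
Since $|\sin k\theta|\leq k|\theta+2\pi l|$, the product $\nabla D[\Phi]\cdot\nabla\tr U^k$ is $O_k(D[\Psi])$ with $\Psi(x)=|x\Phi'(x)|$. By H\"older's inequality the last integral is bounded.
\end{proof}

\section{The main technical ingredients}\label{sec_tech}

\subsection{A normal form for Weierstrass equations}

\begin{lemma}\label{lem_normal}
Let $(\cO,\mathfrak m)$ be the henselian local ring of a smooth $\Bbbk$-variety at a closed point. Let $A,B\in\cO[z]$ reduce to $z^{4e}A_1,z^{6e}B_1$, where $e\geq0$ and the form $W_1$ of $(A_1,B_1)$ has finite order $w$ at $0$. Let $\tilde A,\tilde B\in\Bbbk[z]$ be congruent to $A_1,B_1$ modulo $z^{2w+2}$. Then there are units $\gamma,\psi$ in the henselisation of $\cO[z]$ at $(\mathfrak m,z)$ such that
\[
\gamma^4A(z\psi)=z^{4e}\tilde A+\alpha,\qquad\gamma^6B(z\psi)=z^{6e}\tilde B+\beta,
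\]
where $\alpha,\beta\in\mathfrak m[z]$ have degrees at most $4e+w$ and $6e+w$. If the coefficients of $A$ and $B$ up to these degrees have independent differentials, so do those of $\alpha$ and $\beta$.

If $e=w=0$, there are $\gamma\equiv1$ and $\phi\equiv z$ modulo $\mathfrak m$ with $\gamma^4A(\phi)=A_1$ and $\gamma^6B(\phi)=B_1$.
\end{lemma}

\begin{proof}
The Jacobian of $(\gamma,\phi)\mapsto(\gamma^4A_1(\phi),\gamma^6B_1(\phi))$ at $(1,z)$ is $2W_1/dz$. Hensel's lemma gives the last assertion. Newton's lemma gives $(\gamma,\phi)\equiv(1,z)$ modulo $z^{w+2}$, with coefficients in $\Bbbk$, which transforms $(A_1,B_1)$ into $(\tilde A,\tilde B)$. We apply $(\gamma(z/\phi)^e,\phi)$ to $(A,B)$. This changes the jets by an invertible linear map, and we may now assume $(A_1,B_1)=(\tilde A,\tilde B)$.

To first order, $\gamma=1+f-eg$ and $\psi=1+g$ change the reduction of $(A,B)$ by
\[
\left(z^{4e}(4fA_1+gzA_1'),\ z^{6e}(6fB_1+gzB_1')\right).
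\]
By Cramer's rule, every element of $z^{4e+w+1}\Bbbk[[z]]\oplus z^{6e+w+1}\Bbbk[[z]]$ has this form. We can therefore remove the unwanted terms of high degree modulo $\mathfrak m^2,\mathfrak m^3,\dotsc$ in turn. The coefficients of low degree do not change modulo $\mathfrak m^2$. This gives a formal solution. Nested Artin approximation \cite{Po} gives an algebraic solution which agrees with it to order two and in which the coefficients of $\alpha,\beta$ are still independent of $z$.
\end{proof}

\subsection{Monodromy of the family}

The next proof uses the method of moments of \cite{Ka}.

\begin{lemma}\label{lem_mono}
Let $e\geq2$. At the geometric generic point of $\cA(\cO(e))$, let $V^b$ be the variable part of $\cV^\emptyset$, and let
\[
0\to R\to V_1\to V^b\to0,\qquad R=\cF_0\oplus\cF_\infty,
\]
be its inverse image in $\cV^{\{0,\infty\}}$, where $\cF_x$ is the stalk at $x$. Let $H'\subset GL(V_1)$ be the algebraic monodromy group of the geometric generic fibre of $y\mapsto y(\infty)\in\Aff^2$. Then $H'$ contains $1+\Hom(V^b,R)$, and its image in $GL(V^b)$ contains $Sp(V^b)$ or $SO(V^b)$.
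\end{lemma}

\begin{proof}
Consider a fibre with $\Delta(\infty)\neq0$ over a finite field $\mathbb F_Q$. By \eqref{eq_mean},
\[
\tr\Theta_y=-Q^{-1/2}\sum_{x\in\mathbb F_Q}(\tr g_x-\E_x\tr g_x)+O(Q^{-1/2}).
\]
On the whole fibre, the summands are bounded, centred and $8$-wise independent. Their variance is $1+o(1)$ by \eqref{eq_var}. So the eighth moment of $\tr\Theta_y$ is at most $105+o(1)$ as $Q\to\infty$. By purity, its upper limit is the dimension of the geometric coinvariants of $(V^b)^{\otimes8}$. By constructibility, this dimension is also at most $105$ on the generic fibre.

Now $H'$ is normal in the monodromy group $H''$ of the whole family, so its image in $GL(V^b)$ is reductive. Guralnick \& Tiep \cite[Theorem 1.4]{GuTi} proved that, in dimension greater than $6$, a closed reductive subgroup of $Sp$ or $O$ with the same eighth moment contains the derived group. This proves the second claim.

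The extension of $V^b$ by $\cF_0$ does not split. Otherwise, by translation, the extension of $V^b$ by $\cF_{y,x}$ inside $H^1_c(X\setminus x,\cF_y)$ would split as $(y,x)$ varies. But for fixed $y$, its pull-back along a vector $v\in V^b$ is an extension of sheaves on an open subset of $X$, and its class is the restriction of $\pm v$. This class is not zero if $v\neq0$. The same holds for $\cF_\infty$.

By Goursat's lemma, the Lie algebra of $H''$ acts on $V^b\oplus R$ through the product of the classical Lie algebra of $V^b$ and $\mathfrak{sl}_2\times\mathfrak{sl}_2$. Hence $\Hom(V^b,\cF_0)$ and $\Hom(V^b,\cF_\infty)$ are irreducible and not isomorphic. The unipotent radical of $H''$ projects non-trivially on both, so it is $1+\Hom(V^b,R)$. Taking commutators with $H'$ shows that $H'$ contains it.
\end{proof}

\subsection{Local invariants at a non-minimal equation}\label{sec_model}

A \emph{model of height $h$} is a point $y=(\tilde A,\tilde B)\in\cA(\cO(h))$ with $W\neq0$ whose discriminant has no multiple zero on $X\setminus0$. We view it as the point $(z^{4e}\tilde A,z^{6e}\tilde B)$ of $\cA_e=\cA(\cO(h)(e\cdot0))$, and we take $Z=\{0\}$. Let $I_e(\mu)$ be the stalk at $y$ of the sheaf $\cHom(\Sch_\mu\cV^Z,\Ql)$ on $\cA_e$.

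\begin{proposition}\label{prop_inv}
There is an integer $b=b(r,h)$ such that, for $e\geq b$, the restriction $I_{e+1}(\mu)\to I_e(\mu)$ is bijective whenever $\mu'_\kappa\leq12r(e-b)$.
\end{proposition}

We call such partitions $\mu$ \emph{short}.

\begin{proof}
The sheaf $\cV^Z$ is lisse on the open set $\mathcal U\subset\cA_e$ where $\Delta$ is squarefree and $\Delta(0)\neq0$. Let $V$ be its generic stalk. The radical of the pairing on $V$ is $\cF_0$. Let $H\subset GL(V)$ be the algebraic monodromy group on the inverse image of $\mathcal U$ in the strict henselisation of $\cA_e$ at $y$. Then $I_e(\mu)$ is the space of $H$-invariant linear forms on $\Sch_\mu V$. Let $H_1\subset H$ be the analogous group at the geometric generic point $y_1$ of $\cA_0$. Let $C$ and $C_1$ be the spaces of linear forms on $V$ invariant under $H$ and $H_1$.

\emph{Linear invariants.} Let $\cF^Z$ be the universal sheaf on $\cA_e\times(X\setminus Z)$, extended by zero. By duality and proper base change, $C=H^1(X,\mathcal B)$, where $\mathcal B$ is the restriction of $R\cHom(\cF^Z,\Ql)$ to $\{y\}\times X$. The evaluation map to $\Aff^2\times X$ is smooth. So $\mathcal B=\cF_y$ outside $0$, and $\mathcal B_0=R\Gamma(\Aff^2\setminus0,\cF)\otimes R\Gamma(\Gm,\Ql)$. We get
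\[
0\to H^1_c(X\setminus0,\cF_y)\to C\to V_0\to0.
\]
The classes pulled back from $\overline{\mathcal M}$ split this sequence. Both summands are compatible with restriction from $\cA_{e+1}$ to $\cA_e$, which is therefore bijective on $C$. The same description holds for $C_1$, so $c_1=\dim C_1=12rh-(r+1)+2\sigma_r$.

\emph{The group $H_1$.} Write $y_1=(z^{4e}A_1,z^{6e}B_1)$. For indeterminates $a_i,b_i$, consider the arc
\[
\Bigl(z^{4e}A_1+\sum_{i<4e}a_i\varepsilon^{4e-i}z^i,\ z^{6e}B_1+\sum_{i<6e}b_i\varepsilon^{6e-i}z^i\Bigr)
\]
and blow up $z=\varepsilon=0$. The elliptic fibration extends. On the special fibre it is $(A_1,B_1)$ on $X$. On the exceptional line, with coordinate $z/\varepsilon$, it is the generic equation of height $e$ with value $(A_1(0),B_1(0))$ at the node $\infty$. The discriminant is \'etale over the arc and avoids the node. So the only vanishing cycles are at the node, in degree one. Hence $H^1_c(\Gm,\cF)$ of the exceptional line injects in $V$, compatibly with the Galois actions and the pairings.

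In this way the space $V_1$ of lemma~\ref{lem_mono} lies in $V$. It is killed by both summands of $C_1$, and it has dimension $12re-2\sigma_r=\dim V-c_1$. It is therefore the common kernel of $C_1$. Thus $H_1$ preserves $V_1$ and acts trivially on $V/V_1$, and its image in $GL(V_1)$ contains $H'$.

For $x,x'\in V_1$, put $t_{x,x'}(v)=\langle x,v\rangle x'-\langle v,x'\rangle x$. We claim that $t_{x,x'}\in\mathfrak h_1=\operatorname{Lie}H_1$. Lift the classical Lie algebra of $V^b$ to a subalgebra $\mathfrak g$ of $\mathfrak h_1$. This gives an orthogonal decomposition $V=V^b\oplus V^{\mathfrak g}$ with $V^{\mathfrak g}\cap V_1=R$, and it proves the claim for $x,x'\in V^b$. An element of the $V^b$-isotypic part of $\mathfrak h_1$ exchanges the two summands and preserves the pairing, so it is determined by its restriction to $V^b$. By lemma~\ref{lem_mono}, all restrictions in $\Hom(V^b,R)$ occur. So $t_{x,\rho}\in\mathfrak h_1$ for $x\in V^b$ and $\rho\in R$. Finally, $[t_{x,\rho},t_{x',\rho'}]=\langle x,x'\rangle t_{\rho,\rho'}$.

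Let $s=\dim V^b-c_1^2-c_1-1$, and let $f$ be an $H_1$-invariant polynomial on $V^s$. The $t_{x,\rho}$ with $\rho\in\cF_0$ translate a generic $s$-tuple by an arbitrary element of $\cF_0^s$. So $f$ descends to $V/\cF_0$. On this space the $t_{x,x'}$ span the Lie algebra of the pointwise stabiliser of $C_1$. By lemma~\ref{lem_fft}, the $H_1$-invariants form the polynomial algebra $\mathsf P(C_1)$ on the $\langle v_i,v_j\rangle$ and the values at the $v_i$ of a basis of $C_1$.

\emph{The group $H$.} Near $y$, the complement of $\mathcal U$ is the union of $\{\Delta(0)=0\}$ and of the image of
\[
\mathcal I=\{(y',x)\in\cA_e\times X:\Delta(x)=\Delta'(x)=0\}.
\]
The only point of $\mathcal I$ above $y$ is $(y,0)$. Near it, $\mathcal I$ is the inverse image of a cone of $\Aff^4$ under the smooth map given by $1$-jets. Every branch of $\mathcal I$ at $(y,0)$ thus contains the fibre of the vertex, and hence the germ of $\cA_0\times\{0\}$. Likewise, every branch of $\{\Delta(0)=0\}$ contains the germ of $\cA_0$. So the inertia group of each branch has a conjugate in $H_1$. By purity of the branch locus, $H$ is generated by the conjugates of $H_1$.

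The $H$-invariants on $V^s$ are therefore $\bigcap_{g\in H}\mathsf P(gC_1)$. The algebraic independence in lemma~\ref{lem_fft} gives $\mathsf P(C')\cap\mathsf P(C'')=\mathsf P(C'\cap C'')$ for subspaces of dimension at most $c_1$. So the intersection is $\mathsf P(C)$. The same holds for $e+1$ with the same $s$, and restriction maps free generators to free generators. By Cauchy's formula, $I_{e+1}(\mu)\to I_e(\mu)$ is bijective if $\mu_1'\leq s$. Since $s=12re-O_{r,h}(1)$, this settles the case of even $r$.

\emph{Odd $r$.} For squarefree $\Delta$ over any finite field, the product formula \cite{De73} gives the root number $\prod_{\fp\mid\Delta}(-a_\fp)$, and $a_\fp$ is the quadratic character of $6B$ modulo $\fp$. By Pellet's formula and Chebotarev's theorem, $\det\cV^\emptyset$ is geometrically the quadratic Kummer sheaf of $\operatorname{disc}(\Delta)\operatorname{Res}(\Delta,B)$. This function has a simple zero along the divisor where $\Delta$ has a double root at which $B\neq0$, and the closure of this divisor contains $y_1$. So $H_1$ has an element of determinant $-1$ on $V/\cF_0$.

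The only non-trivial composition factors of $V$ under $H_1$ are $V^b$ and $\cF_0$. It follows that the reductive quotient of $H_1$ is $O(V^b)\times SL_2$. By the Levi decomposition, $H_1$ contains $O(V^b)$, acting trivially on a complement $V'$ of dimension $c_1+2(r+1)$. Now
\[
\Sch_\mu V=\bigoplus_\pi\Sch_\pi V^b\otimes\Sch_{\mu/\pi}V',
\]
and $\Sch_\pi V^b$ has $O(V^b)$-invariants only if $\pi$ has even rows. In that case $\pi_1'=\pi_2'\leq\mu_2'$. So $I_e(\mu)=I_{e+1}(\mu)=0$ if $\mu_1'>\mu_2'+\dim V'$. The restriction is therefore bijective whenever $\mu_2'\leq s-\dim V'$.
\end{proof}

\subsection{Localisation along the curve}\label{sec_legs}

Let $Z$ and $P$ be disjoint finite subsets of $X$. Let $\mathbf 1_P$ be the constant sheaf on the closed subset of $\cA(\cL)$ where $\ord_x\Delta\geq2$ for all $x\in P$. On $\cA(\cL)\times X^k$, put
\[
\mathcal K_k=\mathbf 1_P\otimes\bigotimes_{i=1}^k\cF^Z_i[1],
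\]
where $\cF_i^Z$ is the universal sheaf at the $i$-th point, extended by zero at $Z$. The symmetric group $\mathfrak S_k$ acts with the Koszul sign rule. Let $\cA'$ be a linear subspace of $\cA(\cL)$ and let $y\in\cA'$ satisfy $W\neq0$. Define
\[
\cP_k(\cA')=R\cHom\left(\mathcal K_k|_{\cA'\times X^k},\Ql[2k]\right)\big|_{\{y\}\times X^k}.
\]
By duality, proper base change and the K\"unneth formula, we have equivariantly
\begin{equation}\label{eq_legs}
R\Gamma(X^k,\cP_k(\cA'))=R\cHom_{\cA'}\left(\mathbf 1_P\otimes(\cV^Z)^{\otimes k},\Ql\right)_y.
\end{equation}
Let $Y$ be the union of $Z$, $P$ and the zeros of the discriminant of $y$. The universal sheaf is lisse near $\{y\}\times(X\setminus Y)$. Smooth base change thus gives an equivariant isomorphism, natural in $\cA'$,
\begin{equation}\label{eq_free}
\cP_k(\cA')=\cP_{k-l}(\cA')\boxtimes\cF_y[1]^{\boxtimes l}\quad\text{on }X^{k-l}\times(X\setminus Y)^l.
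\end{equation}

\begin{lemma}\label{lem_perv}
The complex $\cP_k(\cA')$ lies in ${}^pD^{\geq0}$. All subquotients of its perverse cohomology sheaves have global cohomology only in degree $0$. In particular $H^0(X^k,\cdot)$ is exact on them, and $H^j(X^k,\cP_k(\cA'))=H^0(X^k,\pH^j\cP_k(\cA'))$.
\end{lemma}

\begin{proof}
Let $d=\dim\cA'$. Before restriction to the fibre, the complex is the Verdier dual of $\mathcal K_k[2d]\in{}^pD^{\leq-d}$. Restriction to the zero set of one function lowers perverse degrees by at most one \cite[4.1.10]{BBD}. This gives the first claim.

Stratify each factor $X$ by $X\setminus Y$ and the points of $Y$. By \eqref{eq_free}, $\cP_k(\cA')$ lies in the triangulated category generated by the external products of skyscrapers at points of $Y$ and of the middle extension of $\cF_y[1]$. These products are simple perverse sheaves, and their cohomology is in degree $0$.
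\end{proof}

Let $\varpi\colon X^k\to X^{(k)}$ be the quotient by $\mathfrak S_k$. It is finite, so $\varpi_*$ is perverse exact.

\begin{lemma}\label{lem_one}
For a model $y$, with $Z=\{0\}$, $P=\emptyset$ and $e\geq b$, the map
\[
\varpi_*\pH^0\cP_k(\cA_{e+1})\to\varpi_*\pH^0\cP_k(\cA_e)
\]
is an isomorphism on the $\mu$-isotypic part for every short partition $\mu$ of $k$.
\end{lemma}

\begin{proof}
We use induction on $k$. Near a divisor having exactly $l\geq1$ points outside $Y$, \eqref{eq_free} shows that the map is induced from $\mathfrak S_{k-l}\times\mathfrak S_l$ and from the map for $k-l$. A partition contained in a short one is short. So the kernel and cokernel of the $\mu$-part vanish near such a divisor, and they have finite support. Their global sections vanish by \eqref{eq_legs}, lemma~\ref{lem_perv} and proposition~\ref{prop_inv}.
\end{proof}

\section{A uniform stability theorem}\label{sec_stab}

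\begin{theorem}\label{thm_stab}
Let $r,K\geq1$ and $0<\eta<1$. There are $c>0$ and $n_0$, depending only on $r,K,\eta$, with the following property. Let $\cL$ have degree $n\geq n_0$, and put $d=10n+2$. Let $Z,P\subset X(\Bbbk)$ be disjoint, with $|Z|+|P|\leq cn$, and let $z_0\in Z$. Let $\lambda$ be a partition with
\[
\tau_K(\lambda)\leq(1-\eta)12\kappa rn,
\]
and put $\cS^Z=\mathbf 1_P\otimes\Sch_\lambda\cV^Z$. Then the Gysin map
\[
H_c^{2d-i}(\cA(\cL),\cS^Z)\to H_c^{2d+20-i}(\cA(\cL(z_0)),\cS^Z)
\]
is bijective for $i\leq cn$.
\end{theorem}

Note that the first $K$ rows of $\lambda$ may be arbitrarily long.

\subsection{Choice of the parameters}

Put $w_0=\lceil64/\eta\rceil$, $h=w_0+1$ and $b=b(r,h)$. Fix $e>b+K$ so large that $T=\lfloor n/(e+9)\rfloor$ satisfies
\begin{equation}\label{eq_T}
\frac{(1-\eta)n}{e-b-K}\leq\left(1-\frac\eta2\right)T
\end{equation}
for all large $n$. Choose $c$ and $n_0$ so that \eqref{eq_T} holds and $cn+1<\eta T/4$ for $n\geq n_0$.

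We shall choose distinct points $z_1,\dotsc,z_T$ outside $Z\cup P$. Put $Z_t=Z\cup\{z_1,\dotsc,z_t\}$. For $S\subset\{0,\dotsc,T\}$, put
\[
\cA_S=\cA\Bigl(\cL\Bigl(\sum_{t\in S}z_t\Bigr)\Bigr),\qquad\cA^+=\cA_{\{0,\dotsc,T\}}.
\]
For $S\subset\{0,\dotsc,t\}$, the complexes $R\cHom_{\cA_S}(\cS^{Z_t},\Ql)$ form a cube under restriction. It comes from the cube of constant sheaves of the $\cA_S$. With functorial injective resolutions on the pro-\'etale site, it is a strictly commutative cube of complexes. Let $\cT_t$ be its total complex, the vertex $S$ being shifted by $[|S|]$.

The Gysin map is dual to the restriction map on the groups $\operatorname{Ext}^i(\cS^Z,\Ql)$. So we have to prove that $H^i(\cT_0)=0$ for $i\leq cn$, where $H^i$ denotes global hypercohomology.

\subsection{Stabilising at generic points}

\begin{lemma}\label{lem_move}
One can choose $z_1,\dotsc,z_T$ so that the natural maps $H^i(\cT_{t-1})\to H^i(\cT_t)$ are injective for all $i$ and $t$.
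\end{lemma}

\begin{proof}
Choose a coordinate $\xi$ with $\infty\notin Z\cup P$, and trivialise $\cL$ on $\Aff^1$. For $z\in\Aff^1$, identify $\Pi=\Aff^{10}$ with the space of polar parts
\[
\Bigl(\sum_{i=1}^4\alpha_i(\xi-z)^{-i},\ \sum_{i=1}^6\beta_i(\xi-z)^{-i}\Bigr).
\]
Then $\cA_{\{0,\dotsc,t\}}=\cA(\cL)\times\Pi^{t+1}$. Let $\mathcal G$ be the fibre of the Gysin morphism $\delta_0\to\Ql[20]$ on $\Pi$, so that $R\Gamma_c(\Pi,\mathcal G)=0$. The dual of $R\Gamma(\cT_t)$ is
\[
\mathbf N_t=R\Gamma_c\left(\cA(\cL)\times\Pi^{t+1},\cS^{Z_t}\otimes\mathcal G^{\boxtimes(t+1)}\right)[2d].
\]
The map $\mathbf N_t\to\mathbf N_{t-1}$ comes from $\mathcal G\to\delta_0$ on the last factor and from $\cV^{Z_t}\to\cV^{Z_{t-1}}$.

Suppose that $z_1,\dotsc,z_{t-1}$ are chosen. Let $z_t$ vary in a small Zariski neighbourhood $\Omega$ of $z_0$, \emph{including $z_0$ itself}. We use the sum of the polar parts to define the equation, and we take compactly supported cohomology over the complement of $Z_{t-1}\cup\{z_t\}$. The $\mathbf N_t$ are then the stalks of a constructible complex on $\Omega$, and this complex maps to the constant complex $\mathbf N_{t-1}$.

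At $z_t=z_0$ we have $Z_t=Z_{t-1}$, and the sheaf depends on the polar parts $\pi_0$ and $\pi_t$ only through $\pi_0+\pi_t$. The cone of the map is obtained by replacing the last $\mathcal G$ by $\Ql[20]$. Taking $\pi_0+\pi_t$ as a new variable, we see that it has the factor $R\Gamma_c(\Pi,\mathcal G)=0$. So the map is an isomorphism at $z_0$. A morphism from a constructible sheaf to a constant sheaf which is surjective at one point is surjective nearby. Hence all but finitely many $z_t$ are suitable.
\end{proof}

From now on, put $\cD_S=R\cHom_{\cA_S}(\cS^{Z_T},\Ql)$, viewed on $\cA^+$. Let $\cT'$ be the cone of $\cD_{\{0\}}\to\cD_\emptyset$. The injection $H^i(\cT_0)\to H^i(\cT_T)$ factors through $H^i(\cT')$. It is therefore enough to prove that
\begin{equation}\label{eq_goal}
H^i(\cT')\to H^i(\cT_T)\quad\text{is zero for }i\leq cn.
\end{equation}

\subsection{Restriction to non-minimal equations}

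Let $\Sigma=\cA(\cL')$ with $\cL'=\cL(-e(z_1+\dotsb+z_T))$. The degree of $\cL'$ is $n'\geq9T$. For $y\in\Sigma$, let $\Delta_1$ and $W_1$ be the forms attached to $y$ as a point of $\cA(\cL')$. Put $w_x=\ord_xW_1$ and $Y=Z_T\cup P\cup\{\Delta_1=0\}$.

By lemma~\ref{lem_W}, the locus $\sum_{x\in Y}w_x\geq8T+8$ lies in a closed $\Gm$-stable subset of $\Sigma$ of codimension at least $2T+2$. We can therefore find $\dim\Sigma-(2T+2)$ weighted homogeneous polynomials on $\Sigma$, of positive degree, whose zero set $\Xi$ meets this subset only at the origin. Thus
\begin{equation}\label{eq_w}
\sum_{x\in Y}w_x<8T+8\qquad(y\in\Xi\setminus0).
\end{equation}

\begin{lemma}\label{lem_lef}
The restriction $H^i(\cT_T)\to H^i(\Xi\setminus0,\cT_T)$ is injective for $i\leq T$.
\end{lemma}

\begin{proof}
The complex $\cD_S$ is equivariant for a contracting action of $\Gm$. So its cohomology on $\cA^+$ and its cohomology on $\Xi$ both equal its stalk at $0$ \cite{Sp}. Let $d_S=\dim\cA_S$. Since $\cS^{Z_T}$ is a sheaf, $\cD_S\in{}^pD^{\geq d_S}$. Since $\Xi$ is defined in $\cA_S$ by $d_S-(2T+2)$ equations, $\cD_S|_\Xi\in{}^pD^{\geq2T+2}$. Hence $\cT_T|_\Xi\in{}^pD^{\geq T+1}$, and its cohomology with support at $0$ vanishes in degrees $\leq T$.
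\end{proof}

\subsection{Local acyclicity of the cube}

\begin{lemma}\label{lem_cube}
Let $y\in\Xi\setminus0$ and $j<\eta T/4$. The complex attached to the cube of vector spaces $S\mapsto\mathcal H^j(\cD_S)_y$ is exact.
\end{lemma}

\begin{proof}
Let $k=|\lambda|$. We use \S\ref{sec_legs} on $\cA^+$, with $Z_T$ in place of $Z$. Let $\cQ^j$ be the complex of perverse sheaves on $X^{(k)}$ attached to the cube $S\mapsto\varpi_*\pH^j\cP_k(\cA_S)$. By \eqref{eq_legs} and lemma~\ref{lem_perv}, it suffices to prove that the $\lambda$-isotypic part of $\cQ^j$ is exact. This can be checked \'etale locally near each divisor $\sum k_xx$.

Let $Y'$ consist of $Z_T\cup P$ and the multiple zeros of $\Delta_1$. As a point of $\cA^+$, the equation $y$ has the form $(z^{4e_x}A_1,z^{6e_x}B_1)$ at $x$. Here $e_x=e+1$ at $z_1,\dotsc,z_T$, while $e_{z_0}=1$ and $e_x=0$ elsewhere. A multiple zero of $\Delta_1$ has $w_x\geq1$, so \eqref{eq_w} gives
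\[
\sum_{x\in Y'}(w_x+1)\leq2(8T+8)+2T\leq4n'+1.
\]
Hence the coefficients of $A$ and $B$ up to the degrees $4e_x+w_x$ and $6e_x+w_x$, at all the points $x\in Y'$, are independent linear forms on $\cA^+$.

Call $z_t$ \emph{good} if $t\geq1$ and $w_{z_t}\leq w_0$. By \eqref{eq_w}, at least $(1-\eta/4)T$ points are good. At a good point $x$, choose a model of height $h$ congruent to $(A_1,B_1)$ modulo $z^{2w_x+2}$. Such a model exists by independence of jets, because a multiple zero at a given point is a condition of codimension two.

We apply lemma~\ref{lem_normal} at each $x\in Y'$. For $(\tilde A,\tilde B)$ we take the model at the good points and $(A_1,B_1)$ at the others. The coefficients of all the polynomials $\alpha,\beta$ form part of a system of \'etale coordinates of $\cA^+$ at $y$. Let $J_x$ be the affine space of those attached to $x$. In the new coordinate on $X$, the universal elliptic curve near $(y,x)$ is pulled back from $J_x\times\Aff^1$. The change of coordinate fixes $x$. So the extension by zero at $x$, the condition at $x$ in $\mathbf 1_P$ and the condition at $x$ which defines $\cA_S$ are pulled back from there too. Near $(y,x)$ with $x\notin Y'$, the universal sheaf is pulled back from $\Aff^1$ alone: either it is lisse, or the last assertion of lemma~\ref{lem_normal} applies. There we let $J_x$ be a point.

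Thus $\cA^+\times X^k$ is \'etale locally the product of the $J_x\times\Aff^{k_x}$ and of a smooth variety. The complex $\mathcal K_k$ and the cube of subspaces are products accordingly, equivariantly for $\prod\mathfrak S_{k_x}$. External products commute with $R\cHom$ and are perverse exact \cite[4.2.7, 4.2.8]{BBD}. We obtain, locally,
\[
\cQ^j=\bigoplus_{\sum j_x=j}\operatorname{Ind}_{\prod\mathfrak S_{k_x}}^{\mathfrak S_k}\ \boxtimes_x\,\cQ_x^{j_x},\qquad j_x\geq0.
\]
The complex $\cQ_x^{j_x}$ has two terms if $x$ is one of the $z_t$, and one term otherwise. At a good point, lemma~\ref{lem_normal} applied to the model shows that $\cQ_x^0$ is the germ of the map of lemma~\ref{lem_one}. Its short isotypic parts are therefore exact.

Decompose each factor into isotypic parts $\mu_x$. If a term contributes to $\lambda$, the Littlewood--Richardson rule shows that $\sum_x\mu_x$ dominates $\lambda$, whence
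\[
\sum_x\tau_K(\mu_x)\leq\tau_K(\lambda).
\]
A partition $\mu$ which is not short has $\tau_K(\mu)\geq12\kappa r(e-b-K)$. By \eqref{eq_T}, at most $(1-\eta/2)T$ of the $\mu_x$ are not short. Moreover, fewer than $\eta T/4$ of the $j_x$ are non-zero. So some good point has $j_x=0$ and $\mu_x$ short. The term has an exact factor, and is exact.
\end{proof}

\subsection{End of the proof of theorem \ref{thm_stab}}

Let $i\leq cn$. On $\Xi\setminus0$, replace every $\cD_S$ by its truncation $\tau_{\leq i+1}\cD_S$. Let $\widetilde\cT'$ and $\widetilde\cT_T$ be the resulting total complexes. The cone of $\widetilde\cT'\to\cT'$ lies in degrees $>i$. So every class of $H^i(\Xi\setminus0,\cT')$ comes from $\widetilde\cT'$, and its image in $H^i(\Xi\setminus0,\cT_T)$ comes from $\widetilde\cT_T$. But $\widetilde\cT_T$ is acyclic by lemma~\ref{lem_cube}. With lemma~\ref{lem_lef}, this proves \eqref{eq_goal}. \qed

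\section{Statistics for low-lying zeros}\label{sec_stat}

In this section $C,c,q_0,n_0$ are positive constants which depend only on $r,K,\eta$, and may change from line to line.

\subsection{Expectation of long Dirichlet polynomials}

For variables $u_1,\dotsc,u_K$ and $v_1,\dotsc,v_K$, let $G_\fp$ be the Euler factor at $\fp$ of $\prod_i\Lambda_y(u_i)/\Lambda_y(v_i)$. Let $\iota_\fp$ be the characteristic function of $\fp^2\mid\Delta$. Put
\[
\mathsf R(u,v)=\prod_\fp\frac{\E_\fp((1-\iota_\fp)G_\fp)}{\E_\fp(1-\iota_\fp)}.
\]

\begin{proposition}\label{prop_trace}
Let $q\geq q_0$ and $n\geq n_0$. Let $\mathbf j,\mathbf a\in\mathbb N^K$ with $|\mathbf j|\leq(1-\eta)12\kappa rn$, and put $k=|\mathbf j|+|\mathbf a|$. The coefficients of $u^{\mathbf j}v^{\mathbf a}$ in
\[
\E_n\prod_{i=1}^K\frac{\Lambda_y(u_i)}{\Lambda_y(v_i)}\qquad\text{and in}\qquad\mathsf R(u,v)
\]
differ by at most $C^{n+k}q^{-cn}$.
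\end{proposition}

\begin{proof}
We call an error of this size \emph{negligible}. Let $c_0\leq1$ be the constant of theorem~\ref{thm_stab}. Choose a place $\mathfrak z$ of degree $\delta=\lfloor c_0n/4\rfloor$, and let $Z$ be its set of geometric points. For any equation $y$, let $f(y)$ be the coefficient of $u^{\mathbf j}v^{\mathbf a}$ in $\prod_{\fp\neq\mathfrak z}G_\fp$. If $W\neq0$, then $(-1)^{|\mathbf j|}f(y)$ is the trace of Frobenius on the stalk of
\begin{equation}\label{eq_sheaf}
\bigotimes_{i=1}^K\wedge^{j_i}\cV^Z\otimes\Sym^{a_i}\cV^Z.
\end{equation}
In height $n$ the stalks of $\cV^Z$ have dimension $O(n)$, so $|f(y)|\leq C^{n+k}$. Cauchy's formula on $|u_i|=|v_i|=1/2$ shows that omitting the factor at $\mathfrak z$ is negligible.

For a squarefree divisor $P$ of degree less than $\delta$, put
\[
\mathsf S_P(\cL)=q^{-\dim\cA(\cL)}\sum_{\substack{y\in\cA(\cL)(\Fq)\\W\neq0,\ P^2\mid\Delta}}f(y).
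\]

\emph{The sieve.} The sum of the M\"obius function $\mu(P)$ over $P^2\mid\Delta$ with $\deg P<\delta$ detects $\cE_n$, unless $\Delta$ has at least $\delta$ distinct multiple zeros. In any case it is at most $2^{6n}$ in absolute value. By independence of jets, the exceptional $y$ lie in codimension at least $\delta-1$. Each of them lifts to a rational point of the variety of pairs $(y,g)$, where $g$ is monic and squarefree of degree at least $\delta-1$ and $g^2\mid\Delta\neq0$. This variety is quasi-finite over $\cA(\cO(n))$. After adjoining the cofactor and B\'ezout coefficients, it is given by conditions of degree at most $3$ in $O(n)$ variables. By \eqref{eq_WZ} and the trace formula, it has at most $C^nq^{10n+3-\delta}$ points. Up to a negligible error, we thus have
\begin{equation}\label{eq_sieve}
q^{-10n-2}\sum_{y\in\cE_n}f(y)=\sum_{\deg P<\delta}\mu(P)\mathsf S_P(\cO(n)).
\end{equation}

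\emph{Increasing the height.} By Pieri's rule, \eqref{eq_sheaf} is a sum of sheaves $\Sch_\lambda\cV^Z$ with $\tau_K(\lambda)\leq|\mathbf j|$. Choose $\cL_1=\cO(n)(l\mathfrak z)$ of degree $n_1\in[k+n,k+2n]$. We apply theorem~\ref{thm_stab} one geometric point at a time. The Gysin map from $\cA(\cO(n))$ to $\cA(\cL_1)$ is then bijective in the top $c_0n$ degrees, and it is defined over $\Fq$. We bound the other degrees by Deligne's theorem \cite{De80} and lemma~\ref{lem_betti}. This gives
\[
|\mathsf S_P(\cO(n))-\mathsf S_P(\cL_1)|\leq C^{n+k}q^{-c_0n/2}.
\]
There are $O(q^\delta)$ divisors $P$, so the total error is negligible.

\emph{Large height.} For any $y$ we have trivially $|f(y)|\leq C^{k+1}q^{k/2}$. By lemma~\ref{lem_W} and \eqref{eq_WZ}, dropping the condition $W\neq0$ changes $\mathsf S_P(\cL_1)$ by at most $C^{n+k}q^{-2n}$. Now $f$ is a sum of products of local terms at places of total degree at most $k$. By independence of jets, the completed sum is exactly the coefficient of $u^{\mathbf j}v^{\mathbf a}$ in
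\[
\prod_{\fp\mid P}\E_\fp(\iota_\fp G_\fp)\prod_{\fp\nmid P\mathfrak z}\E_\fp G_\fp.
\]
On $|u_i|=|v_i|=1/2$ we have $\E_\fp(\iota_\fp G_\fp)\ll|\fp|^{-2}$, and $\E_\fp G_\fp=1+O(2^{-\deg\fp}|\fp|^{-1})$ by \eqref{eq_mean}. We can therefore extend \eqref{eq_sieve} to all $P$ prime to $\mathfrak z$, and restore the factor at $\mathfrak z$, at a cost $O(2^kq^{-\delta/2})$. We obtain the coefficient of $\prod_\fp\E_\fp((1-\iota_\fp)G_\fp)$. It remains to divide by the case $k=0$.
\end{proof}

\subsection{Expectation of the irreducible characters}

\begin{proposition}\label{prop_char}
Let $q\geq q_0$ and $n\geq n_0$. Let $\lambda$ be admissible, with $\lambda_{K+1}\leq K$ and
\begin{equation}\label{eq_cols}
\lambda_1'+\dotsb+\lambda_K'\leq(1-\eta)\kappa N.
\end{equation}
Then
\[
|\E_n\chi_\lambda(\Theta_y)-a_\lambda|\leq C^{n+|\lambda|}q^{-cn},
\]
where $a_\lambda$ does not depend on $n$, $a_\emptyset=1$ and $a_\lambda\ll_{q,r,K}q^{-|\lambda|/8}$.
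\end{proposition}

\begin{proof}
For a symmetric series $f$, let $f[v-u]$ be its image under the substitution of power sums $p_l\mapsto\sum_i(v_i^l-u_i^l)$. We expand $G_\fp$ to order two and use \eqref{eq_mean} and \eqref{eq_var}. On $|u_i|,|v_i|\leq q^{1/7}$, the remainder is $O(|\fp|^{-15/14})$. Since $\prod_\fp(1-|\fp|^{-1}x^{\deg\fp})=(1-x)(1-x/q)$, we obtain
\[
\mathsf R(u,v)=\mathsf Z[v-u]\prod_i\frac{\Lambda_0(u_i)}{\Lambda_0(v_i)}\,\mathsf A(u,v),
\]
where $\mathsf A$ is holomorphic and bounded on this polydisc and $\mathsf A(0,0)=1$.

By Giambelli's formula and the expansion of hook Schur functions \cite[I.3]{Mac}, $s_\lambda$ is a signed sum of at most $K!(|\lambda|+1)^K$ products $h_{a_1}\dotsm h_{a_K}e_{j_1}\dotsm e_{j_K}$. These have degree $|\lambda|$ and satisfy $|\mathbf j|\leq\lambda_1'+\dotsb+\lambda_K'$. The scalar product of $f$ with such a product is, up to sign, the coefficient of $u^{\mathbf j}v^{\mathbf a}$ in $f[v-u]$. By \eqref{eq_little}, $\chi_\lambda(\Theta_y)$ is thus a signed sum of these coefficients of
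\[
\mathsf Z[v-u]^{-1}\prod_i\frac{\Lambda_0(v_i)}{\Lambda_0(u_i)}\prod_i\frac{\Lambda_y(u_i)}{\Lambda_y(v_i)}.
\]
Let $a_\lambda$ be the same sum of coefficients of $\mathsf A$. The coefficients of the first two factors grow polynomially, uniformly in $q$. So proposition~\ref{prop_trace} gives the estimate, and Cauchy's inequality bounds $a_\lambda$.
\end{proof}

\subsection{Proof of theorem \ref{thm_C}}

By \eqref{eq_D} and the Murnaghan--Nakayama rule, $F$ is a linear combination of Schur functions $s_\mu(U)$ with $\mu_{m+1}\leq m$ and $|\mu|\leq m\nu N$. Hence $F=\sum F_\lambda\chi_\lambda$, over admissible $\lambda$ with the same two properties. In the orthogonal case, $F\det$ has a similar expansion with $\lambda_{m+1}\leq m$ and $|\lambda|\leq(m\nu+1)N$.

We check \eqref{eq_cols} with $K=m$. In case (1), its left-hand side is at most $N/2$ for even $r$ and at most $3N/2$ for odd $r$, by admissibility. So we may take $\eta=1/4$. In case (2), it is at most $|\lambda|$, and a suitable $\eta$ exists by hypothesis.

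The coefficients $F_\lambda$ are bounded by lemma~\ref{lem_rmt}, and there are at most $2^{(m\nu+1)N}$ of them. Proposition~\ref{prop_char} gives
\[
\E_nF(\Theta_y)=\int_GF+\sum_{\lambda\neq\emptyset}F_\lambda a_\lambda+O\left(C^{(1+m\nu)n}q^{-cn}\right).
\]
The error term tends to $0$ if $q$ is large enough and $\nu$ is at most a small multiple of $\log q$. The sum tends to $0$ by lemma~\ref{lem_rmt} and dominated convergence. The same argument applies to $F\det$ and to $\det$. In particular $\E_n\epsilon_y\to0$ for odd $r$. The signed statement follows from
\[
\E_n^\epsilon F=\frac{\E_n(F(1+\epsilon\det))}{\E_n(1+\epsilon\det)}.
\]
This proves theorem~\ref{thm_C}. \qed

\subsection{Proof of theorems \ref{thm_A}, \ref{thm_B} and \ref{thm_D}}

Theorem~\ref{thm_A} is the case $m=1$ of theorem~\ref{thm_C}, combined with the limiting one-level densities of $USp(N)$ and of the two components of $O(N)$ \cite{KaSa}.

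For theorem~\ref{thm_B}, fix $\Phi_1\geq0$ with $\Phi_1(0)=1$ and Fourier support in $[-1,1]$. Take $\Phi(x)=\Phi_1(\nu x)$ with $\nu=c(r)\log q$. Then $\rho_y\leq D[\Phi](\Theta_y)$. By theorem~\ref{thm_A}, the upper limit in question is at most $\int\Phi\ll\nu^{-1}$ for odd $r$. For even $r$, it is at most
\[
\int_{\mathbb R}\Phi(x)\left(1-\frac{\sin2\pi x}{2\pi x}\right)dx\ll\nu^{-3}.
\]
The last assertion follows because $\rho_y-(1-\epsilon_y)/2$ is a non-negative integer.

For theorem~\ref{thm_D}, case (2) of theorem~\ref{thm_C} reduces us to Haar measure. When $k_1+\dotsb+k_m\leq\kappa N$, the integral of $\prod\tr U^{k_i}$ over $G$ is the same as if the $\tr U^k$ were independent Gaussian variables of variance $k$ \cite{DiEv,HuRu,St}. So the first $m$ centred moments of $D[\Phi]$ are those of a Gaussian variable of variance
\[
\frac4{N^2}\sum_{k\geq1}k\,\widehat\Phi\left(\frac kN\right)^2=2\int_{\mathbb R}|x|\widehat\Phi(x)^2dx+o(1).
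\]
This completes the proofs. \qed

\appendix

\section{Algebraic toolbox}\label{sec_app}

\subsection{On the invariants of a stabiliser}

\begin{lemma}\label{lem_fft}
Let $V$ be a non-degenerate symplectic or orthogonal complex vector space, and let $C$ be a subspace with basis $\gamma_1,\dotsc,\gamma_c$. Consider on $V^s$ the functions $\langle\gamma_l,v_i\rangle$ and $\langle v_i,v_j\rangle$, with $i<j$ in the symplectic case and $i\leq j$ in the orthogonal case. If $s+c\leq\dim V$, they are algebraically independent. If $s+c^2+c<\dim V$, they generate the polynomials killed by the Lie algebra of the pointwise stabiliser of $C$.
\end{lemma}

\begin{proof}
These functions have independent differentials wherever the $v_i$ and $\gamma_l$ are linearly independent. This gives the first claim.

Let $\mathsf G$ be $Sp(V)$ or $SO(V)$. The stabiliser $\mathsf G_C$ is connected. Let $\mathsf F\subset V^c$ be the fibre of the Gram map through $(\gamma_l)$. By Witt's theorem, its linearly independent tuples form the orbit $\mathsf G/\mathsf G_C$, and the Gram map is smooth there. The dependent tuples have codimension $\dim V-c+1\geq c^2+2$ in $V^c$. So $\mathsf F$ is a normal complete intersection in which the complement of the orbit has codimension at least two. The $\mathsf G_C$-invariants on $V^s$ are thus the $\mathsf G$-invariants on $V^s\times\mathsf F$. They lift to $V^{s+c}$ since $\mathsf G$ is reductive. We conclude by the first fundamental theorem of invariant theory \cite{GoWa}; no determinant occurs because $s+c<\dim V$.
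\end{proof}

\subsection{On sums of Betti numbers}

Wan \& Zhang \cite[\S1.1]{WaZh}, improving on Katz, proved that a subvariety $\mathsf X$ of $\Aff^M$ defined by any number of equations of degree at most $d$ satisfies
\begin{equation}\label{eq_WZ}
\sum_i\dim H^i_c(\mathsf X,\Ql)\leq3(24d+12)^M.
\end{equation}
As in \cite{Sa}, we use coefficients of polynomials as coordinates in order to keep $d$ bounded.

\begin{lemma}\label{lem_betti}
Let $\deg\cL=n$, $Z\neq\emptyset$ and $|Z|+|P|\leq n$. Let $\cS$ be the tensor product of $\mathbf 1_P$ and the sheaf \eqref{eq_sheaf}, and put $k=|\mathbf j|+|\mathbf a|$. Then
\[
\sum_i\dim H^i_c(\cA(\cL),\cS)\leq C(r,K)^{n+k}.
\]
\end{lemma}

\begin{proof}
Put a point of $Z$ at infinity. By the K\"unneth formula, we may compute the cohomology on the product of $\{W\neq0,\ P^2\mid\Delta\}$ with $2K$ symmetric powers of $X\setminus Z$. The coefficients are the invariant or anti-invariant parts of the direct images of the tensor products of the universal sheaves.

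Write each of the $2K$ monic polynomials as $f_1f_2\dotsm$, with $f_1$ squarefree and $f_{l+1}\mid f_l$. Fixing the degrees gives at most $2^k$ strata. Up to a universal homeomorphism, each stratum is parametrised by $y$ and these chains. On it, the sheaf is a direct summand of a tensor product with one factor for each $f_l$. This factor has stalk $\bigotimes_{f_l(x)=0}\mathcal H_{y,x}^{\otimes r}$, possibly twisted by the sign character of the roots of $f_l$.

The complex $\mathcal H[-1]$ is the part of the compactly supported cohomology of the affine cubic which is odd under $x_2\mapsto-x_2$. So, up to a shift and a sign twist, our factor is a direct summand of the direct image with compact supports from the variety of $r$-tuples of solutions of
\[
x_2^2\equiv x_1^3+Ax_1+B\pmod{f_l}.
\]
We correct the sign twist, if necessary, by adding one solution modulo $f_l$ of the equation of a constant elliptic curve.

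As coordinates on the total space we take the coefficients of the following polynomials:
\begin{itemize}
\item $A$, $B$, the $f_l$ and the $f_l/f_{l+1}$;
\item the successive quotients and remainders of $A$ and $B$ on division by $f_1,f_2,\dotsc$;
\item the $x_1$ and $x_2$, and the cofactors in the congruences, written with these remainders;
\item the B\'ezout coefficients of $f_1$ and $f_1'\prod_{z\in Z\setminus\infty}(\xi-z)$.
\end{itemize}
The auxiliary polynomials are uniquely determined. There are $O_{r,K}(n+k)$ coordinates, and all the equations have degree at most $3$. We apply \eqref{eq_WZ} to this variety and to its closed subset $W=0$.
\end{proof}

\end{document}
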